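\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\D}{\mathrm D}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Prehomogeneous zeta functions]
{On Deligne's conjecture for prehomogeneous zeta functions}
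\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Deligne's conjecture for Hecke characters of totally imaginary fields,
with its exact reciprocity law, from Tate's zeta integral to a class of
prehomogeneous vector spaces with finite generic stabilizers. The result covers
the Dirichlet series attached to cubic, quartic and quintic rings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deligne \cite{De} predicted that a critical value of a motivic L-function, divided
by a certain period, lies in the coefficient field of the motive. For algebraic Hecke
characters this is now a theorem. A Hecke L-function is also the zeta function of the
simplest prehomogeneous vector space, the affine line under $\GL_1$. We show that the
theorem holds for many other prehomogeneous vector spaces, although their zeta
functions are in general not Euler products and are not known to come from motives.

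For a finite product $K$ of totally imaginary number fields, let $\CE_K$ be the set of
homomorphisms $K\to\C$ and let $\A_{K,\mathrm f}$ be the ring of finite ad\`eles. An
algebraic Hecke character of $K$ with values in a number field $E$ is a locally constant
homomorphism $\chi:\A_{K,\mathrm f}^\times\to E^\times$ such that, for each
$\rho\in\CE_E$,
\[
\rho\circ\chi|_{K^\times}=\prod_{\tau\in\CE_K}\tau^{n_\tau}
\]
with integers $n_\tau$ depending on $\rho$. We regard the finite part $L(s,\chi)$ of its
L-function as a function with values in $E\otimes_\Q\C=\C^{\CE_E}$. If $K$ is a field,
the integer $n_\tau+n_{\bar\tau}$ is the weight of $\chi$, and $\chi$ is critical when
exactly one of $n_\tau,n_{\bar\tau}$ is negative for every $\tau$. Deligne's conjecture
then reads
\begin{equation}\label{deligne}
L(0,\chi)/c^+(\chi)\in E,
\end{equation}
where $c^+(\chi)\in(E\otimes_\Q\C)^\times$ is the Deligne period.

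Blasius \cite{Bl} proved \eqref{deligne} for CM fields. For general $K$, Kings and Sprang
\cite{KS} obtained algebraicity and integrality statements, and Kufner \cite{Ku} deduced
\eqref{deligne} from their construction. Jin, Liu and Sun \cite{JLS} gave a second proof by
completing a program of Harder and Schappacher \cite{HS}. Their main theorem compares
$L(0,\chi)$ with the L-value of the restriction of $\chi$ to the maximal CM subfield of $K$.
It is this comparison that we generalize.

Let $k$ be a CM field of degree $2d$. By an \emph{\'etale space} over $k$ we mean a
$k$-vector space $V$ of dimension $N\geq1$, together with a connected reductive subgroup
$G\subset\GL(V)$ with Lie algebra $\g$, such that
\begin{itemize}
\item[(E1)] $G$ contains the scalars, has dimension $N$, and has an open orbit $V^\circ$;
\item[(E2)] if $x\in V(\bar k)\setminus V^\circ(\bar k)$, then the Lie algebra of the
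stabilizer $G_x$ is not contained in $[\g,\g]$.
\end{itemize}
Vectors in $V^\circ$ are called regular, and the others singular. Fix bases of $V$ and $\g$,
the latter being $\xi_1,\dots,\xi_N$, and put $\Delta(x):=\det(\xi_1x,\dots,\xi_Nx)$. Then
$\Delta(gx)=\det(g)\Delta(x)$, and $V^\circ$ is defined by $\Delta\neq0$. The absolutely
irreducible factors of $\Delta$ are the components of a polynomial map $f:V\to K$, where $K$
is an \'etale $k$-algebra. We have $f(gx)=\nu(g)f(x)$ for a homomorphism
$\nu:G\to\Res_{K/k}\GL_1$. For $\tau\in\CE_K$ above $\iota\in\CE_k$, let $m_\tau$ be the
multiplicity of $f_\tau$ in $\Delta$, as polynomials on $V_\iota:=V\otimes_{k,\iota}\C$.

An algebraic Hecke character $\chi$ of $K$ is \emph{critical for $V$} if there is a CM type
$\Phi$ of $k$ with
\begin{equation}\label{critical}
n_\tau\leq-m_\tau\quad\text{if }\tau|_k\in\Phi,\qquad
n_\tau\geq0\quad\text{if }\tau|_k\notin\Phi .
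\end{equation}
The type $\Phi$ depends on $\rho$, but its existence does not. The restriction $\check\chi$ of
$\chi\circ\nu$ to the scalars is then a critical Hecke character of $k$. Fix a Haar measure on
$G(\A_{k,\mathrm f})$ for which compact open subgroups have rational volume. For a Schwartz
function $\phi$ on $V(\A_{k,\mathrm f})$, the zeta function of Sato and Shintani \cite{SS} is,
in ad\`elic form,
\[
Z(s,\phi,\chi):=\sum_{x\in G(k)\backslash V^\circ(k)}\frac1{\#G_x(k)}
\int_{G(\A_{k,\mathrm f})}\phi(gx)\,\chi(f(gx))\,|\Delta(gx)|^s\,dg .
\]
It converges absolutely when $\mathrm{Re}(s)$ is large. Our main result is the following.

\begin{thm}\label{main}
Let $(G,V)$ be an \'etale space over $k$. Let $\chi$ be critical for $V$, and suppose that
$\chi$ and $\phi$ take values in a number field $E$. Then $Z(s,\phi,\chi)$ continues
meromorphically to $\C$, is holomorphic at $s=0$, and
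\[
\frac{Z(0,\phi,\chi)}{\Omega(\chi)\,c^+(\check\chi)}\in E\subset E\otimes_\Q\C .
\]
\end{thm}

The factor $\Omega(\chi)$ is defined in \eqref{Omega}, and depends only on $G$ and the CM types.
Its components are algebraic multiples of $(2\pi i)^{-du}$, where $u$ is the number of positive
roots of $G$.

Tate's space $(\Res_{K/k}\GL_1,K)$ is \'etale, and its zeta function is $L(s,\chi)$ for a suitable
$\phi$. In this case $\Omega(\chi)c^+(\check\chi)$ is the Deligne period of $\chi$, so Theorem
\ref{main} contains \eqref{deligne} and the main theorem of \cite{JLS}. Of the known cases of
\eqref{deligne}, our proof uses only that of Blasius.

Every distinguished parabolic subgroup of an adjoint semisimple group gives an \'etale space (Lemma
\ref{grading}). In particular, the groups $G_2$, $F_4$ and $E_8$ give the spaces
\[
\mathrm{Sym}^3K^2,\qquad K^2\otimes\mathrm{Sym}^2K^3,\qquad K^4\otimes\wedge^2K^5
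\]
over any number field $K$ with maximal CM subfield $k$. Their regular orbits classify the \'etale
$K$-algebras of degree $3$, $4$ and $5$ \cite{WY}, and their zeta functions count rings of these
ranks, with resolvents in the last two cases \cite{Sh,Bh}. Here $f$ is the discriminant and
$m_\tau=1$, so Theorem \ref{main} applies to every critical Hecke character of $K$. This includes
the central values. We spell out the cubic case.

\begin{cor}\label{cubic}
Let $\chi$ be a critical algebraic Hecke character of a totally imaginary number field $K$, with
values in $E$ and conductor dividing $\mathfrak m$.
\begin{itemize}
\item[(a)] Let $R$ run over the cubic $\CO_K$-algebras whose discriminant $\mathfrak d_R$ is nonzero
and prime to $\mathfrak m$. Then
\[
\frac1{L(0,\chi^2)L(-1,\chi^2)}\cdot
\sum_R\frac{\chi(\mathfrak d_R)}{\#\Aut R}\,\mathrm N\mathfrak d_R^{-s}\,\Big|_{s=0}\in E .
\]
\item[(b)] Suppose that $\chi$ has weight at most $-3$. Let $F$ run over the \'etale cubic
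$K$-algebras unramified at $\mathfrak m$, and omit the Euler factors at $\mathfrak m$. Then the series
\[
\sum_F\frac{\chi(\mathfrak d_F)}{\#\Aut F}\cdot
\frac{L(0,\chi^2\circ\mathrm N_{F/K})}{L(0,\chi^6)}\cdot
\frac{L(0,\chi^{12})}{L(0,\chi^4\circ\mathrm N_{F/K})}
\]
converges absolutely in $E\otimes_\Q\C$ to an element of $E$.
\end{itemize}
Both statements remain true if the splitting types at the primes dividing $\mathfrak m$ are prescribed.
\end{cor}

Each term in (b) lies in $E$ by the Harder--Schappacher comparison. The new assertion is that the
infinite sum lies in $E$ as well. Prescribing one inert prime restricts the sum to cubic fields.

Special values of prehomogeneous zeta functions have been studied for self-dual cones and for
symmetric matrices over $\Q$, see \cite{SO,IS}. We know of no earlier algebraicity theorem of the
above kind for the three exceptional spaces. We prove nothing about spaces with infinite generic
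stabilizers. Condition (E2) is of the type commonly imposed for the $p$-adic functional equation
\cite{Sa}. It is used only in Lemma \ref{reduction}, and we do not know whether it can be dropped.

The proof begins as in \cite{HS,JLS}, by integrating an Eisenstein class for $\GL(V)$ over a locally
symmetric space $Y$ of $G$. For Tate's space of a field, $Y$ is compact. In general it is not, and
then its cohomology in top degree is zero. The main step is therefore to construct, algebraically, a
class with compact support. Our starting point is the Eisenstein--Kronecker class of Kings and Sprang,
in a dual form on the universal vector extension of a CM abelian variety. (For related classes see
\cite{BCG,Du}, and for their Galois conjugates see \cite{Ku}.) At a point of $Y$ we replace the abelian
variety by translates of the subvariety generated by the short lattice vectors. For suitable $\phi$ these
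translates miss the origin outside a compact subset of $Y$. The passage to such $\phi$ uses two
auxiliary places, as in the simple trace formula.

\section{\'Etale spaces and periods}

From now on we compose $\chi$ and $\phi$ with an embedding of $E$ and regard them as complex valued. For
$\sigma\in\Aut(\C)$, the character $\sigma\chi:=\sigma\circ\chi$ is critical for $V$ with type $\sigma\Phi$.
We abbreviate $f^n:=\prod_\tau f_\tau^{n_\tau}$ and $\nu^n:=\prod_\tau\nu_\tau^{n_\tau}$.

\subsection{\'Etale spaces}

A vector is regular if and only if its stabilizer is finite. Hence a power of any character of $G$ is the
character of a rational relative invariant, and so is a monomial in the components of $\nu$. Thus (E2) says
that $\nu(G_x)$ is infinite for every singular $x$.

A hermitian form on $V_\iota$ that is invariant under a maximal compact subgroup gives an antilinear
bijection $V_\iota\to V_\iota^*$, which intertwines the actions up to the Cartan involution. Therefore
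$(G,V^*)$ is again an \'etale space. Its irreducible relative invariants have the characters
$\nu_\tau^{-1}$ and the multiplicities $m_\tau$. Products and Weil restrictions preserve (E1) and (E2).

\begin{lem}\label{grading}
Let $c$ be a cocharacter of a connected semisimple $k$-group, and suppose that the resulting grading
$\bigoplus\g_j$ of the Lie algebra satisfies $\dim\g_0=\dim\g_1>0$. Then $\g_1$ is an \'etale space under the
image of the centralizer of $c$.
\end{lem}

\begin{proof}
There is an open orbit by \cite{Vi}, and $c$ acts by scalars, so (E1) holds. Let $x$ be singular. Complete
it to an $\mathfrak{sl}_2$-triple $(x,h,y)$ with $h\in\g_0$ and $y\in\g_{-1}$, taking $h=y=0$ if $x=0$. Put
$h_0:=2\,dc(1)$ and $z:=h_0-h$. Then $z$ is semisimple with integer eigenvalues and centralizes the triple.
It is nonzero, since otherwise $[\g_0,x]=\g_1$. For the Killing form we get $(h,z)=0$, and hence
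$(h_0,z)=(z,z)>0$. As $h_0$ is central in $\g_0$, this shows that $z\notin[\g_0,\g_0]$.
\end{proof}

\subsection{Periods}

Let $k_0$ be the maximal totally real subfield of $k$ and let $\delta_0$ be a square root of its discriminant.
Then $\sigma(\delta_0)=\sgn(\sigma)\delta_0$, where $\sgn(\sigma)$ is the sign of the permutation induced by
$\sigma$ on the embeddings of $k_0$. We fix an order on these embeddings. It orders the infinite places of $k$,
and also every CM type.

Fix $x_0\in V^\circ(k)$. For each infinite place $v$ choose a maximal compact subgroup $U_v\subset G(k_v)$
containing the stabilizer of $x_0$. Write $\mathfrak p_v\oplus\mathfrak u_v$ for the Cartan decomposition, and
orient $\mathfrak p_v$ once and for all. An embedding $\iota$ inducing $v$ identifies $k_v$ with $\C$. It
therefore orients $U_v$, through multiplication by $i$ from $\mathfrak p_v$ to $\mathfrak u_v$. Let $\omega_G$ be
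the invariant $N$-form on $G$ dual to $\xi_1\wedge\dots\wedge\xi_N$. Put
\begin{equation}\label{Omega}
\delta(G,\iota):=\frac1{(2\pi i)^N}\int_{U_v}\iota(\omega_G),\qquad
\delta_\Phi:=\prod_{\iota\in\Phi}\delta(G,\iota),\qquad
\Omega(\chi):=\delta_0^{N-1}\delta_\Phi .
\end{equation}
For Tate's space we may take $\delta(G,\iota)=\det(\tau_i(\xi_j))^{-1}$, where $\tau_1,\dots,\tau_N$ lie above
$\iota$ and are ordered by their places. The square of this number is the image under $\iota$ of a fixed element
of $k^\times$. So $\Omega(\chi)$ agrees modulo $E^\times$ with the known factor $c^+(\chi)/c^+(\check\chi)$, see
\cite[Chap.~II, (1.8.11)]{Sc} and \cite[Section 2.2]{JLS}.

We need two facts about critical Hecke characters $\eta$ of $k$. The first is the theorem of Blasius \cite{Bl}:
\begin{equation}\label{blasius}
\sigma\bigl(L(0,\eta)/c^+(\eta)\bigr)=L(0,\sigma\eta)/c^+(\sigma\eta)\qquad(\sigma\in\Aut(\C)).
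\end{equation}
The second is that $\delta_0\,c^+(\eta)$ is multiplicative in $\eta$ modulo $E^\times$, among characters of one CM
type. Indeed, it is the product over the CM type of the periods of the rank one motive of $\eta$, and these are
multiplicative under tensor products \cite[\S8]{De}.

Theorem \ref{main} is equivalent to the next statement.

\begin{thm}\label{main'}
Let $\chi$ be critical for $V$. Then $Z(s,\phi,\chi)$ is meromorphic on $\C$ and holomorphic at $0$, and for every
$\sigma\in\Aut(\C)$,
\[
\sigma\left(\frac{Z(0,\phi,\chi)}{\Omega(\chi)\,c^+(\check\chi)}\right)
=\frac{Z(0,\sigma\phi,\sigma\chi)}{\Omega(\sigma\chi)\,c^+(\sigma\check\chi)} .
\]
\end{thm}

Call $\phi$ \emph{regular} if it is a pure tensor, one local factor is supported on regular vectors, and the
Fourier transform of another local factor is supported on regular vectors of $V^*$. This property is preserved by
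$G(\A_{k,\mathrm f})$. It is also preserved by $\Aut(\C)$, which only rescales the additive character.

\begin{lem}\label{reduction}
For every $\phi$ there are finitely many regular $\phi_j$ such that, for all $\sigma\in\Aut(\C)$ and large
$\mathrm{Re}(s)$,
\[
Z(s,\sigma\phi,\sigma\chi)=\sum_jc_{j,\sigma}(s)\,Z(s,\sigma\phi_j,\sigma\chi).
\]
Here $c_{j,\sigma}$ is meromorphic on $\C$ and holomorphic at $0$, and $c_{j,\sigma}(0)=\sigma(c_{j,1}(0))$.
\end{lem}

\begin{proof}
We may assume that $\phi$ is a pure tensor. Let $p$ be a prime that splits completely in $K$ and above which $\chi$
is unramified. Let $v\mid p$ be a place of $k$, and $v_1,\dots,v_r$ the places of $K$ above $v$. Write $f_i,\nu_i,m_i$
for the corresponding factors, characters and multiplicities. For each of the finitely many $G(k_v)$-orbits $o$ in
$V^\circ(k_v)$, and $t=(t_1,\dots,t_r)$, put
\[
z_o(\varphi,t):=\int_o\varphi(x)\prod_it_i^{\ord f_i(x)}\,\frac{dx}{|\Delta(x)|}.
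\]
The function $Z(s,\phi,\chi)$ depends on $\phi_v$ only through the values $z_o(\phi_v,t)$ at $t_i=\chi(v_i)p^{-m_is}$,
and it does so linearly.

Let $\mathcal R$ be the ring obtained from $\C[t_1^{\pm1},\dots,t_r^{\pm1}]$ by inverting all $1-p^at^b$ with $a\in\Z$
and $0\neq b\in\Z_{\geq0}^r$. Then $z_o(\varphi,t)\in\mathcal R$, by the argument of Denef \cite{Den}. Namely, $o$ is
semialgebraic. After resolving singularities, each $f_i$ is locally a unit times a monomial with nonnegative exponents,
and membership in $o$ depends only on the coordinates modulo $l$-th powers for some $l$. The integral becomes a finite sum
of products of geometric series.

Every element of $\mathcal R$ is holomorphic at $t=(\chi(v_i))_i$. To see this, fix $\iota\in\CE_k$ and a $p$-adic valuation
of $\overline\Q$ that induces $v$ through $\iota$. The valuations of the $\chi(v_i)$ are then the $n_\tau$ with $\tau$ above
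$\iota$. By \eqref{critical}, the valuation of $t^b$ is negative for $\iota\in\Phi$ and nonnegative otherwise. So $t^b$ is not
a power of $p$.

We claim that for each $\varphi$ there are $c_j\in\mathcal R$ and $\varphi_j$ such that
\begin{equation}\label{local}
z_o(\varphi,t)=\sum_jc_j(t)\,z_o(\varphi_j,t)\quad\text{for all }o,
\end{equation}
where we may require either all $\varphi_j$, or all $\widehat\varphi_j$, to be supported on regular vectors. In the first
case take the characteristic function of a small ball in each orbit. Its integral is a nonzero monomial in $t$.

For the second case, let $z^*_{o'}$ be the analogous integrals on $V^*$, and put $t_i^*:=p^{-m_i}t_i^{-1}$. The distributions
$\widehat\varphi\mapsto z_o(\varphi,t)$ and $\widehat\varphi\mapsto z^*_{o'}(\widehat\varphi,t^*)$ transform under $G(k_v)$ by
the same character. So the first differs from a linear combination of the others by a semi-invariant distribution on the singular
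set. The orbit of a singular vector $y$ carries such a distribution only if the character takes values in $p^\Z$ on $G_y(k_v)$,
as the modulus character does. By (E2), some $g\in G_y(k_v)$ has $b:=(\ord\nu_i(g))_i\neq0$, and the condition forces $t^b\in p^\Z$.
Hence no singular orbit carries one if $t$ avoids countably many hypersurfaces. For an algebraic action, this implies that the
singular set carries none \cite[6.9, 6.15]{BZ}. For such $t$, a function killed by all $z^*_{o'}$ is thus killed by all $z_o$. Now let
$\widehat\varphi_{o'}$ be the characteristic function of a small ball in $o'$. Then \eqref{local} holds with
$c_{o'}=z^*_{o'}(\widehat\varphi,t^*)/z^*_{o'}(\widehat\varphi_{o'},t^*)$. This lies in $\mathcal R$, because $\mathcal R$ is stable
under $t\mapsto t^*$.

With $dx$ rational, the Laurent coefficients of $z_o(\varphi,t)$ are rational linear combinations of values of $\varphi$. We may
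therefore apply $\sigma$ to the coefficients in \eqref{local}. The lemma follows on using the two cases at two different primes.
\end{proof}

\section{The zeta integral}

Put $e:=dN$, $V_\infty:=V\otimes_\Q\R$, $G_\infty:=G(k\otimes_\Q\R)$ and $U:=\prod_vU_v$. Let $|\cdot|_\infty$ be the normalized absolute
value of $k\otimes_\Q\R$, and let $G^1$ be the kernel of $|\det|_\infty$ on $G_\infty$. The symmetric space
\[
X:=G_\infty/U\R_{>0}=G^1/U
\]
has dimension $e-1$. The $\mathfrak p_v$ give it an orientation that does not depend on $\Phi$. Fix a $U$-invariant Euclidean norm on
$V_\infty$. For $h=gU$ with $g\in G^1$ put $\|x\|_h:=\|g^{-1}x\|$, and measure dual vectors and other tensors at $h$ in the same way.

The rule $gx_0\mapsto gU\R_{>0}$ defines an equivariant map $\kappa:V^\circ_\infty\to X$, which is proper modulo $\R_{>0}$. Consequently,
if $\kappa(x)$ is within a bounded distance of $h=gU$, then $g^{-1}x/\|x\|_h$ stays in a compact subset of $V^\circ_\infty$. In particular
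\begin{equation}\label{cone}
|\Delta(x)|_\infty\asymp\|x\|_h^{2e}\quad\text{for such }x.
\end{equation}

\subsection{Reduction theory}

Let $\Gamma\subset G(k)$ be a torsion free arithmetic subgroup and put $Y:=\Gamma\backslash X$. Let $V=\bigoplus V_\mu$ be the weight
decomposition under a maximal $k$-split torus of $G$. Let $S\subset G^1$ be the group generated by the $c(\R_{>0})$, where $c$ runs over the
cocharacters of this torus with $\det\circ c=1$. The existence of fundamental Siegel sets \cite[12.2, 13.1]{Bo} gives
\[
X=\bigcup_{\xi,a}\Gamma\xi aC,
\]
where $C$ is compact, $\xi$ runs over a finite subset of $G(k)$, and $a$ runs over a lattice in $S$. Put $|a|:=\max_\mu a^{\pm\mu}$, and let
$\hgt(h)$ be the least $|a|$ such that $h\in\Gamma\xi aC$ for some $\xi$. Subsets of $Y$ of bounded height are relatively compact, and
$\hgt^{-1}$ is integrable on $Y$.

\begin{lem}\label{siegel}
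Let $M$ be a $\Gamma$-stable lattice in $V$ or in $V^*$. There are $\epsilon,T>0$ such that, uniformly in $h\in X$,
\begin{itemize}
\item[(a)] every regular $x\in M$ satisfies $\|x\|_h\gg\hgt(h)^\epsilon$;
\item[(b)] for $R\geq1$ there are $O((R\hgt(h))^{2e})$ vectors $x\in M$ with $\|x\|_h\leq R$;
\item[(c)] every $k$-linear form that kills all $x\in M$ with $\|x\|_h\leq T$ is singular.
\end{itemize}
\end{lem}

\begin{proof}
By symmetry we take $M\subset V$. After replacing $M$ by the finitely many lattices $\xi^{-1}M$, we may assume that
$\|x\|_h\asymp\|a^{-1}x\|$ with $|a|=\hgt(h)$. This gives (b).

Let $x$ be regular and let $I$ be the set of $\mu$ with $x_\mu\neq0$. The rational polyhedral cone $\{a\in S:a^\mu\geq1\text{ for }\mu\in I\}$
is trivial. Otherwise there is a cocharacter $c\neq1$ with $\det\circ c=1$ for which $x':=\lim_{t\to0}c(t)x$ exists. Then $x'$ is fixed by $c$
and $\Delta(x')=\Delta(x)\neq0$, which is impossible. By homogeneity $\max_{\mu\in I}a^{-\mu}\geq|a|^\epsilon$. There are finitely many sets $I$,
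and the nonzero components of vectors of $M$ are bounded below. This proves (a).

For large $T$, the span of the vectors in (c) contains every $V_\mu$ with $a^\mu\geq1$. A linear form $\lambda$ killing these spaces satisfies
$a^{-j}\lambda\to0$ as $j\to\infty$. Since $\det a=1$, the analogue of $\Delta$ on $V^*$ vanishes at $\lambda$.
\end{proof}

By (a) and (b), for every $B$ and all sufficiently large $B'$ we have
\begin{equation}\label{majorant}
\int_Y\hgt(h)^B\sum_{x\in M\text{ regular}}\|x\|_h^{-B'}\,dh<\infty .
\end{equation}

\subsection{Unfolding}

Choose a neat compact open subgroup $U_{\mathrm f}\subset G(\A_{k,\mathrm f})$ that fixes $\phi$ and is killed by $\chi\circ\nu$. Write
$G(\A_{k,\mathrm f})$ as a finite disjoint union of double cosets $U_{\mathrm f}g_jG(k)$, and put $\Gamma_j:=G(k)\cap g_j^{-1}U_{\mathrm f}g_j$.
The group $\Gamma_j$ acts freely on $V^\circ(k)$, and $\nu^n$ is trivial on it. Hence
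\begin{equation}\label{unfold}
Z(s,\phi,\chi)=\mathrm{vol}(U_{\mathrm f})\sum_j\chi(\nu(g_j))\,|\det g_j|^s\,\zeta_{\Gamma_j}(s,\phi(g_j\,\cdot\,),\chi),
\end{equation}
where
\[
\zeta_\Gamma(s,\phi,\chi):=\sum_{x\in\Gamma\backslash V^\circ(k)}\phi(x)\,f^n(x)\,|\Delta(x)|_\infty^{-s}.
\]
Up to a constant, a sum over $\Gamma\backslash V^\circ(k)$ is the integral over $h\in Y$ of the sum over those $x$ with $\kappa(x)$ within distance
$1$ of $h$. The character $|\nu^n|$ defines a function on $Y$ that is bounded by a power of the height. So \eqref{cone} and \eqref{majorant} show that
$\zeta_\Gamma$, and with it $Z$, converges absolutely for large $\mathrm{Re}(s)$.

\subsection{Short vectors}

Until Section \ref{sec:aut} we fix a regular $\phi$, and a torsion free arithmetic group $\Gamma$ that fixes $\phi$ and is killed by $\nu^n$. Choose a
$\Gamma$-stable $\CO_k$-lattice $L\subset V$ under which $\phi$ is periodic. Then $\phi$ is a function on $V/L$ with finite support $\Sigma$. The
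preimage $\widetilde\Sigma\subset V$ consists of regular vectors. Let $L^*\subset V^*$ be the dual lattice for the trace pairing, and for $\lambda\in L^*$ put
\[
\mathbf e_\lambda(x):=\exp(2\pi i\,\mathrm{tr}_{k/\Q}\langle\lambda,x\rangle),\qquad
\widehat\phi(\lambda):=\sum_{x\in\Sigma}\phi(x)\mathbf e_\lambda(x).
\]
Since $\phi$ is regular, $\widehat\phi(\lambda)=0$ for every singular $\lambda$.

Fix also a $\Gamma$-stable lattice $M\subset V$, independently of $L$, and let $T$ be as in Lemma \ref{siegel}. Define
\[
W(h):=\text{the $k$-span of }\{u\in M:\|u\|_h\leq2T\}.
\]
This is equivariant under $\Gamma$, and $W(h')\subset W(h)$ for all $h'$ near $h$.

\begin{lem}\label{short}
\begin{itemize}
\item[(a)] For every $h$, the sum of $\phi$ over each class of $\Sigma$ modulo $W(h)$ is zero.
\item[(b)] For every $R\geq0$, the set of $h\in Y$ such that $\widetilde\Sigma+W(h)_\infty$ contains a vector of length at most $R$ is relatively compact.
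\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{siegel}(c), $\widehat\phi$ vanishes on $L^*\cap W(h)^\perp$. This is the character group of $V_\infty/(L+W(h)_\infty)$, which gives (a). The real
space $W(h)_\infty$ is spanned by vectors of $L\cap W(h)$ whose lengths are bounded independently of $h$. So under the condition in (b), $\widetilde\Sigma$ itself
contains a vector of length at most $R+O(1)$. That vector is regular, and Lemma \ref{siegel}(a) bounds $\hgt(h)$.
\end{proof}

\section{The archimedean forms}

\subsection{A Dolbeault complex}

Write $V\otimes_\Q\C=V_\Phi\oplus V_{\overline\Phi}$, where $V_\Phi:=\bigoplus_{\iota\in\Phi}V_\iota$, with coordinates $(z,z')$. The real subspace $V_\infty$ is given
by $z'=\bar z$, and we identify it with $V_\Phi$. The complex torus $A:=V_\Phi/L$ is an abelian variety of dimension $e$, and its universal vector extension is
$A^\natural=(V\otimes_\Q\C)/L$. Both have torsion subgroup $V/L$. A $k$-subspace $W\subset V$ defines an abelian subvariety $A_W$, whose universal vector extension is a
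closed subgroup $A_W^\natural\subset A^\natural$.

Let $\CA^\bullet$ be the sheaf on $A(\C)\times X$ of smooth forms in $d\bar z$ and the cotangent directions of $X$, with coefficients polynomial in $z'$. The function
$y:=z'-\bar z$ is invariant under $V_\infty$ and vanishes at torsion points. In the coordinates $(z,y)$ the differential $d_X+\bar\partial$ is
\[
\D=d_X+\sum_jd\bar z_j\wedge\Bigl(\frac\partial{\partial\bar z_j}-\frac\partial{\partial y_j}\Bigr).
\]
Restricting to the points of $\Sigma\subset A^\natural$ and summing with the weights $\phi$ gives a chain map $\alpha\mapsto\phi(\alpha)$ to the de Rham complex of $X$.

\subsection{The kernel and its residue}

Factor $f^n=f_-(z)f_+(z')$. By \eqref{critical}, $f_+$ is a polynomial. Put $\Delta_\Phi(z):=\prod_{\iota\in\Phi}\Delta(z_\iota)$. Let $dz$ be the $e$-form on $V_\Phi$ given by
the basis of $V$ and the order of $\Phi$. Let $\mathrm{Av}$ be the projection onto the constants, equivariant for $\prod_{\iota\in\Phi}G_\iota$, of the ring of regular functions
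on $V_\Phi^\circ$. The residue pairing $r\mapsto(P\mapsto\Res_0(P\,r\,dz))$ identifies the algebraic local cohomology $H^e_0(V_\Phi,\CO)$ with the space of linear forms on
$\C[V_\Phi]$ that vanish in large degrees. So there is a unique
\[
r_\chi\in H^e_0(V_\Phi,\CO)\otimes\C[V_{\overline\Phi}]\quad\text{with}\quad
\Res_0(P\,r_\chi\,dz)=\mathrm{Av}(Pf_-\Delta_\Phi)\,f_+ .
\]
It satisfies $g^*r_\chi=\nu^n(g)r_\chi$ for $g\in G(k\otimes_\Q\C)$. In particular it is fixed by $\Gamma$.

Let $\Upsilon$ be a closed $G_\infty$-invariant $(e-1)$-form on $X\times X$, supported within a bounded distance of the diagonal, with integral $1$ over each $\{h'\}\times X$. One
may take a compactly supported Mathai--Quillen form \cite{MQ} of the tangent bundle and transport it by the exponential map. Define
\[
\Psi:=f_-(z)f_+(z')\,(\kappa\times\mathrm{id})^*\Upsilon\pmod{dz_1,\dots,dz_e}.
\]
Since $\kappa$ is proper modulo $\R_{>0}$, this extends by zero to a smooth form on $(V_\Phi\setminus0)\times X$. We have $\D\Psi=0$ and $g^*\Psi=\nu^n(g)\Psi$ for $g\in G_\infty$.

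\begin{lem}\label{residue}
For fixed $h$, the class defined by $\Psi$ in analytic local cohomology at $z=0$ is $c_0\delta_\Phi r_\chi$, where $c_0\in\Q^\times$ is independent of $\chi$ and $\Phi$.
\end{lem}

\begin{proof}
Up to a sign depending only on $e$, the class pairs with $P$ to give $(2\pi i)^{-e}\int P\,dz\wedge\Psi$, the integral being over a sphere about $0$. The integrand is closed and is
supported in the cone over a compact subset of $V^\circ_\Phi$. We may therefore integrate over the hypersurface $G^1x_0$ instead, which $\kappa$ fibres over $X$. The orbit map has degree
$\#G_{\infty,x_0}$ and pulls $dz/\Delta_\Phi$ back to $\bigwedge_{\iota\in\Phi}\iota(\omega_G)$. Hence, on every fibre,
\[
\frac1{(2\pi i)^e}\int_{gUx_0}Pf_-\,dz=\frac{\delta_\Phi}{\#G_{\infty,x_0}}\,\mathrm{Av}(Pf_-\Delta_\Phi).
\]
What remains is the integral of $\Upsilon$ over $X\times\{h\}$, a sign depending only on $e$. Finally, by our choice of orientation of $U_v$, the complex orientation of $G_\infty$ defined by $\Phi$
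differs from that of $\bigoplus\mathfrak p_v\oplus\bigoplus\mathfrak u_v$ by a sign depending only on $d$ and $N$.
\end{proof}

Fix a smooth function $\psi:\R_{\geq0}\to[0,1]$ that is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $R\geq1$ put $\psi_R(z):=\psi(|\Delta(z)|_\infty/R^{2e})$. Let $\Psi_R$ and $\Xi_R$ be the sums
of the $L$-translates of $\psi_R\Psi$ and $\bar\partial\psi_R\wedge\Psi$ respectively. By \eqref{cone}, the latter two forms are supported where $\|z\|_h\ll R$, and the second vanishes near $z=0$. So the sums
are locally finite. Both $\Psi_R$ and $\Xi_R$ are $\Gamma$-invariant. The form $\Xi_R$ is smooth on $A\times X$, and $\D\Psi_R=\Xi_R$ on $(A\setminus0)\times X$. Unfolding gives
\begin{equation}\label{partial}
\int_Y\phi(\Psi_R)=\sum_{x\in\Gamma\backslash V^\circ(k)}\phi(x)\,f^n(x)\,\psi_R(x).
\end{equation}

\subsection{A homotopy along the short vectors}

\begin{lem}\label{homotopy}
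There is a $\Gamma$-equivariant operator $\Theta$ of degree $-1$, local on $X$, from sections of $\CA^\bullet$ over $A\times X$ to forms on $X$, with the following properties.
\begin{itemize}
\item[(a)] $d\,\Theta(\alpha)+\Theta(\D\alpha)=\phi(\alpha)$.
\item[(b)] Near $h$, the form $\Theta(\alpha)$ depends only on the restriction of $\alpha$ to $(\Sigma+A^\natural_{W(h)})\times X$.
\item[(c)] $\int_Y\Theta(\Xi_R)=O(R^{-B})$ for every $B$.
\end{itemize}
\end{lem}

\begin{proof}
Expand $\alpha=\sum_{\lambda\in L^*}\mathbf e_\lambda\alpha_\lambda$, where $\alpha_\lambda$ is a polynomial in $y$ and $d\bar z$ with coefficients in forms on $X$. On $\alpha_\lambda$ the differential acts as
\[
\D_\lambda=d_X-\sum_jd\bar z_j\wedge\frac\partial{\partial y_j}+2\pi i\,\bar\lambda\wedge{},
\]
where $\bar\lambda$ is the constant $(0,1)$-form given by restricting $\mathrm{tr}\circ\lambda$ to $V_{\overline\Phi}$. For regular $\lambda$ define
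\begin{align*}
q(\lambda,h)&:=\sum_{u\in M}\psi(\|u\|_h/T)\sum_{\iota\in\Phi}|\iota\langle\lambda,u\rangle|^2,\\
\beta(\lambda,h)&:=\frac1{2\pi i\,q(\lambda,h)}\sum_{u\in M}\psi(\|u\|_h/T)\sum_{\iota\in\Phi}\iota\langle\lambda,u\rangle\,u_{\bar\iota}\ \in V_{\overline\Phi},
\end{align*}
where $u_{\bar\iota}$ is the component of $u$ in $V_{\bar\iota}$. By Lemma \ref{siegel}(c), $\langle\lambda,u\rangle\neq0$ for some $u\in M$ with $\|u\|_h\leq T$. This number lies in a fixed fractional ideal. Hence $q\gg1$,
uniformly in $\lambda$ and $h$.

Let $i_\beta$ denote contraction of the $d\bar z_j$ with $\beta$. Since $2\pi i\,\bar\lambda(\beta)=1$, we have
\[
\D_\lambda i_\beta+i_\beta\D_\lambda=1+J,\qquad
J:=\sum_j\Bigl(d\beta_j\wedge i_{\partial/\partial\bar z_j}-\beta_j\frac\partial{\partial y_j}\Bigr).
\]
The operator $J$ commutes with $\D_\lambda$. It lowers the total degree in $y$ and $d\bar z$, so it is locally nilpotent. Thus $i_\beta(1+J)^{-1}$ is a contracting homotopy for $\D_\lambda$. Put
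\[
\Theta(\alpha):=\sum_{\lambda\text{ regular}}\widehat\phi(\lambda)\,\bigl(i_\beta(1+J)^{-1}\alpha_\lambda\bigr)\big|_{y=0,\ d\bar z=0}.
\]
This converges with all its derivatives, because $\alpha_\lambda$ decays rapidly while $\beta$ and its derivatives grow polynomially in $\lambda$, locally in $h$. As $\widehat\phi$ vanishes at singular $\lambda$, we obtain (a).

Near $h$, the vector $\beta$ lies in $W(h)_{\overline\Phi}$ and depends only on $\lambda|_{W(h)}$. So we may first restrict $y$ and $d\bar z$ to $W(h)_{\overline\Phi}$, and then sum $\widehat\phi(\lambda)\alpha_\lambda$ over all $\lambda$ with a
given restriction to $W(h)$. The result is a Fourier coefficient of $\sum_{x\in\Sigma}\phi(x)\alpha(x+\cdot\,)$ on $A_{W(h)}$. This proves (b).

For (c), Lemma \ref{siegel}(b) and the bound $q\gg1$ show that $\beta$ and $d\beta$ are bounded at $h$ by a fixed power of $\hgt(h)\|\lambda\|_h$, up to a constant. For fixed $h$, the form $\bar\partial\psi_1\wedge\Psi$ is smooth and compactly
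supported in $z$. Equivariance under $G^1$ and scaling by $R$ therefore give
\[
\|(\Xi_R)_\lambda\|_h\ll_{B'}(R\hgt(h))^{B_0}\,(R\|\lambda\|_h)^{-B'}
\]
for all $B'$, with $B_0$ independent of $B'$. The degree of $\Xi_R$ in $y$ is bounded, and so is $\widehat\phi$. Now (c) follows from \eqref{majorant} for the lattice $L^*$.
\end{proof}

\section{Modular symbols and zeta values}

\subsection{An algebraic modular symbol}

In this subsection $A$ carries the Zariski topology. For a $k$-subspace $W\subset V$, let $\CO_W$ be the direct image on $A$ of the structure sheaf of the closed subvariety $\Sigma+A_W^\natural\subset A^\natural$. In characteristic zero, the structure
sheaf of the universal vector extension of an abelian variety has only the constants as global sections, and has no higher cohomology \cite[Th\'eor\`eme 2.4.1]{La}, \cite{Co}. Hence
\begin{equation}\label{acyclic}
R\Gamma(A,\CO_W)=\{\text{functions on }\Sigma\text{ modulo }W\},
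\end{equation}
placed in degree zero.

Let $\Gr$ be the set of all $k$-subspaces of $V$. Declare a subset open if it is stable under passing to smaller subspaces. Then $h\mapsto W(h)$ is a continuous equivariant map $X\to\Gr$. With their restriction maps, the $\CO_W$ form a
$\Gamma$-equivariant sheaf $\CO_\bullet$ on $A\times\Gr$. Take its derived direct images on $\Gr$ with supports in $\{0\}\times\Gr$, without supports, and from $(A\setminus0)\times\Gr$. Pull them back to $X$ and descend to $Y$. This gives a distinguished
triangle of complexes of sheaves on $Y$,
\begin{equation}\label{triangle}
\CC_0\longrightarrow\CC\longrightarrow\CC'\xrightarrow{\ \partial\ }\CC_0[1].
\end{equation}
Their stalks at $h$ are $R\Gamma_0(A,\CO_{W(h)})$, $R\Gamma(A,\CO_{W(h)})$ and $R\Gamma(A\setminus0,\CO_{W(h)})$.

Since $0\notin\Sigma$, summation over $\Sigma$ with the weights $\phi$ defines a morphism $\phi:\CC'\to\C$. By \eqref{acyclic}, $\CC$ is a sheaf in degree zero, and by Lemma \ref{short}(a) the composite $\CC\to\C$ vanishes. Also
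$\mathrm{Hom}(\CC[1],\C)=0$. So there is a \emph{unique} morphism
\begin{equation}\label{ell}
\ell:\CC_0[1]\to\C\qquad\text{with}\qquad\ell\circ\partial=\phi .
\end{equation}
By Lemma \ref{short}(b) with $R=0$, the origin does not lie on $\Sigma+A_{W(h)}$ for $h$ outside a compact subset of $Y$. Thus $\CC_0$ has compact support.

The logarithm identifies the formal completion of $A^\natural$ along its fibre over $0$ with the completion of $\mathrm{Lie}\,A^\natural=V\otimes_\Q\C$ along $V_{\overline\Phi}$. So $R\Gamma_0(A,\CO_V)$ is concentrated in degree $e$, and $r_\chi$ is a
$\Gamma$-invariant element of its cohomology. We define the modular symbol $\CP(r_\chi,\phi)$ to be the image of $r_\chi$ under
\begin{align*}
H^e_0(A,\CO_V)^\Gamma=H^e(\Gamma,R\Gamma_0(A,\CO_V))&\longrightarrow H^e(Y,\CC_0)=H^e_c(Y,\CC_0)\\
&\xrightarrow{\ \ell\ }H^{e-1}_c(Y,\C)\xrightarrow{\ \int_Y\ }\C .
\end{align*}

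\begin{prp}\label{value}
The series $\zeta_\Gamma(s,\phi,\chi)$ continues meromorphically to $\C$ and is holomorphic at $0$, with
\[
\zeta_\Gamma(0,\phi,\chi)=\pm c_0\,\delta_\Phi\,\CP(r_\chi,\phi).
\]
The sign depends only on $e$.
\end{prp}

\begin{proof}
Let $\overline\CA{}^\bullet$ be the quotient of $\CA^\bullet$ whose stalk at $(z,h)$ consists of the germs of restrictions to $(\Sigma+A^\natural_{W(h)})\times X$. It is a complex of fine sheaves, and it receives a map from the pullback of
$\CO_\bullet$ along $A(\C)\times X\to A\times\Gr$. Let $\mathcal B$ and $\mathcal B'$ be its direct images from $A(\C)\times X$ and from $(A(\C)\setminus0)\times X$, descended to $Y$. Then \eqref{triangle} maps to the triangle of
$\mathcal B\to\mathcal B'$. We realize the cone of this map as $\mathcal B[1]\oplus\mathcal B'$, with differential $(\alpha,\alpha')\mapsto(-\D\alpha,\D\alpha'-\alpha)$. The cone is acyclic outside a compact subset of $Y$.

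By Lemma \ref{homotopy}(a) and (b), the formula
\[
(\alpha,\alpha')\mapsto\phi(\alpha')-\Theta(\alpha)
\]
defines a chain map from the cone to the de Rham complex of $Y$. It restricts to $\phi$ on $\mathcal B'$. By the uniqueness in \eqref{ell}, it induces $\ell$.

The pair $(\Xi_R,\Psi_R)$ is a $\Gamma$-invariant cocycle in the analogous cone for $\CA^\bullet$. It defines an equivariant class of degree $e$ with support in $\{0\}\times X$. This class and $r_\chi$ both come from the subsheaf of polynomials of
bounded degree in $z'$. That subsheaf is a vector bundle on $A$, so its analytic local cohomology at $0$ vanishes below degree $e$. Hence such an equivariant class is determined by its restriction to a single $h$. Near $z=0$ the difference $\Psi_R-\Psi$ is
smooth, so by Lemma \ref{residue} our class is $\pm c_0\delta_\Phi r_\chi$.

By Lemma \ref{short}(b), the image of $(\Xi_R,\Psi_R)$ in $\mathcal B[1]\oplus\mathcal B'$ has compact support in $Y$. Therefore
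\[
\pm c_0\delta_\Phi\,\CP(r_\chi,\phi)=\int_Y\phi(\Psi_R)-\int_Y\Theta(\Xi_R).
\]
Denote the left side by $c$, and let $F(t)$ be the right side of \eqref{partial} for $R^{2e}=t>0$. Then $F(t)=0$ for small $t$. By Lemma \ref{homotopy}(c), $F(t)-c$ decays faster than any power of $t$ as $t\to\infty$. For large $\mathrm{Re}(s)$ we have
\[
\zeta_\Gamma(s,\phi,\chi)\int_0^\infty\psi(t)\,t^{s-1}\,dt=\int_0^\infty F(t)\,t^{-s-1}\,dt .
\]
The first integral is $1/s$ plus an entire function, and the second is $c/s$ plus an entire function. The proposition follows.
\end{proof}

\subsection{$\Aut(\C)$-equivariance}\label{sec:aut}

Put $A_0:=\C^\Phi/\CO_k$, so that $A=L\otimes_{\CO_k}A_0$. Let $\sigma\in\Aut(\C)$. The conjugate $\sigma A_0$ has CM type $\sigma\Phi$, and we fix an $\CO_k$-linear isomorphism $\sigma A_0\cong\C^{\sigma\Phi}/\mathfrak a$, with $\mathfrak a$ a
fractional ideal. The map $k/\CO_k\to k/\mathfrak a$ induced by $\sigma$ on torsion points is $\CO_k$-linear. It is therefore multiplication by a finite id\`ele $t_\sigma$. The map induced on the Lie algebras $k\otimes_\Q\C$ of the universal vector extensions is
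$k$-linear and $\sigma$-linear. It is therefore $b_\sigma\circ(1\otimes\sigma)$ for some $b_\sigma\in(k\otimes_\Q\C)^\times$.

For an algebraic Hecke character $\eta$ of $k$, let $w_\eta$ be the algebraic character of $(k\otimes_\Q\C)^\times$ that extends $\eta|_{k^\times}$. Put
\[
\varepsilon(\sigma,\eta):=(\sigma\eta)(t_\sigma)\,w_{\sigma\eta}(b_\sigma)^{-1}.
\]
This is multiplicative in $\eta$, and it does not depend on $(G,V)$.

\begin{prp}\label{galois}
For every Schwartz function $\phi$, the function $Z(s,\phi,\chi)$ is meromorphic on $\C$ and holomorphic at $0$, and
\[
\sigma\left(\frac{Z(0,\phi,\chi)}{\delta_\Phi}\right)
=\sgn(\sigma)^N\,\varepsilon(\sigma,\check\chi)\,\frac{Z(0,\sigma\phi,\sigma\chi)}{\delta_{\sigma\Phi}}.
\]
\end{prp}

\begin{proof}
By Lemma \ref{reduction} we may assume that $\phi$ is regular. The analytic assertions then follow from \eqref{unfold} and Proposition \ref{value}.

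We have $\sigma A=L\otimes_{\CO_k}\sigma A_0=V_{\sigma\Phi}/\mathfrak aL$. The $\sigma$-linear isomorphism of schemes between $A^\natural$ and $\sigma A^\natural$ commutes with $\Gamma$, and it respects the subgroups attached to each $W$. It carries $\phi$ to
\[
\phi':=(\sigma\phi)(t_\sigma^{-1}\,\cdot\,),
\]
which is again regular. We use the same $M$ and $T$, and thus the same map $X\to\Gr$, on both sides. Every step in the definition of $\CP$ is then transported by $\sigma$, the last step being defined over $\Q$.

It remains to transport $r_\chi$. The map $1\otimes\sigma$ takes $f_\tau$ to $f_{\sigma\tau}$ and $\Delta_\Phi$ to $\Delta_{\sigma\Phi}$, and it commutes with $\mathrm{Av}$ and with residues. It permutes $d$ blocks of $N$ coordinates, so it multiplies $dz$ by
$\sgn(\sigma)^N$. Pushing forward by the scalar $b_\sigma$ multiplies $r_{\sigma\chi}$ by $w_{\sigma\check\chi}(b_\sigma)^{-1}$. Hence
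\[
\sigma\bigl(\CP(r_\chi,\phi)\bigr)=\sgn(\sigma)^N\,w_{\sigma\check\chi}(b_\sigma)^{-1}\,\CP(r_{\sigma\chi},\phi').
\]
Apply this and Proposition \ref{value} to each term of \eqref{unfold}. The same $U_{\mathrm f}$ and $g_j$ serve for $(\phi',\sigma\chi)$. We conclude by the change of variables
$Z(0,\phi',\sigma\chi)=(\sigma\check\chi)(t_\sigma)\,Z(0,\sigma\phi,\sigma\chi)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main'}]
Apply Proposition \ref{galois} first to $(\GL_1,k)$, for which we may take $\delta(G,\iota)=1$. For every critical Hecke character $\eta$ of $k$ of type $\Phi$ it gives
\[
\sigma(L(0,\eta))=\sgn(\sigma)\,\varepsilon(\sigma,\eta)\,L(0,\sigma\eta).
\]
If $\eta$ does not have weight $-1$, then $L(0,\eta)\neq0$. This follows from the Euler product, the nonvanishing on the edge of the critical strip, and the functional equation. For such $\eta$, comparison with \eqref{blasius} yields
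\begin{equation}\label{calibrate}
\varepsilon(\sigma,\eta)=\frac{\sigma(\delta_0\,c^+(\eta))}{\delta_0\,c^+(\sigma\eta)}.
\end{equation}
This applies to $\check\chi^2$ and $\check\chi^3$. Both sides are multiplicative, so \eqref{calibrate} holds for $\check\chi$ too. Substituting it in Proposition \ref{galois} gives
\[
\sigma\left(\frac{Z(0,\phi,\chi)}{\delta_\Phi\,c^+(\check\chi)}\right)
=\sgn(\sigma)^{N-1}\,\frac{Z(0,\sigma\phi,\sigma\chi)}{\delta_{\sigma\Phi}\,c^+(\sigma\check\chi)}.
\]
The factor $\delta_0^{N-1}$ in \eqref{Omega} absorbs the sign. This proves Theorems \ref{main'} and \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cubic}]
Let $k$ be the maximal CM subfield of $K$. We regard all spaces below as spaces over $k$. Let $\GL_2$ act on binary cubic forms by the symmetric cube twisted by $\det^{-1}$. Then $f$ is the discriminant and $\nu=\det^2$. Over a field or a local ring, the orbits and their
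stabilizers correspond to the cubic algebras and their automorphism groups, compatibly with discriminants \cite{GL}. For $v\nmid\mathfrak m$ let $\phi_v$ be the characteristic function of the integral forms. For $v\mid\mathfrak m$ let $\phi_v$ be $\chi_v^{-1}\circ f$ on the
integral forms of unit discriminant and of the permitted splitting types, and zero elsewhere. Then $Z(s,\phi,\chi)$ is the series in (a), up to an entire factor that is a nonzero rational number at $s=0$.

The same group acts on $2\times2$ matrices by left multiplication. This is an \'etale space with $f=\det$ and $m_\tau=2$. The character $\chi^2$ is critical for it, and for the standard test function the zeta value is a nonzero rational multiple of $L(0,\chi^2)L(-1,\chi^2)$.
This product is invertible, since both factors are critical values of even weight. The two spaces have the same group, the same CM types and the same restricted character $\chi^4|_{\A_{k,\mathrm f}^\times}$. So Theorem \ref{main} assigns the same period to both, and (a) follows.

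By Datskovsky and Wright \cite[Theorem 6.1]{DW}, the generating series of the $\CO_K$-orders in $F$, counted by index, is $\zeta_K(2s)\zeta_K(3s-1)\zeta_F(s)/\zeta_F(2s)$, one Euler factor at a time. Moreover the series in (a) with trivial character converges for
$\mathrm{Re}(s)>1$. For weight at most $-3$, the sum in (a) is thus absolutely convergent at $s=0$ and equals
\[
L(0,\chi^4)\,L(-1,\chi^6)\sum_F\frac{\chi(\mathfrak d_F)}{\#\Aut F}\,
\frac{L(0,\chi^2\circ\mathrm N_{F/K})}{L(0,\chi^4\circ\mathrm N_{F/K})},
\]
with the Euler factors at $\mathfrak m$ omitted. In the L-functions over $K$ the omitted factors lie in $E^\times$. So (b) follows from (a) and the relation
\[
\frac{L(0,\chi^2)\,L(-1,\chi^2)\,L(0,\chi^{12})}{L(0,\chi^4)\,L(-1,\chi^6)\,L(0,\chi^6)}\in E^\times .
\]
This relation holds by Theorem \ref{main}. Indeed, the numerator and the denominator are invertible critical zeta values of Tate's space $K^3$ with the same restricted character.
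\end{proof}

\end{document}
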